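\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\sX}{\mathsf X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tang}{\mathbf t}

\title[The Calder\'on problem for forms without boundary jets]{The Calder\'on Problem for Differential Forms\\ with Metrics Continuous at the Boundary}
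\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet-to-Neumann form on differential $p$-forms, measured on any boundary patch, determines a compact Riemannian manifold of dimension $n\geq3$ up to isometry, or up to conformal equivalence if $n=2p+2$. The metric is smooth in the interior, but need only be continuous up to the boundary. Its curvature may grow like the inverse square of the boundary distance, with the corresponding bounds on derivatives. This rate is optimal: for $p=0$, uniqueness fails if any additional unbounded factor is allowed. In particular, the data determine every smooth metric, and every metric with harmonic curvature that extends continuously to the boundary. Since boundary jets need not exist, we replace boundary determination by a contraction estimate for the moments of a mixed projection kernel in hyperbolic geometry.
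\end{abstract}
\maketitle

\section{Introduction and main results}

Let $M$ be a compact connected oriented smooth manifold of dimension $n\geq3$ with nonempty boundary, and let $0\leq p\leq n-2$. We write $\tang$ for pullback to $\partial M$. For a smooth metric $g$, Karpukhin's Dirichlet-to-Neumann operator \cite{Kar}, a variant of the operator of Belishev--Sharafutdinov \cite{BS}, is
\[
 \Lambda_g\varphi:=\tang(\iota_{\nu_g}d\omega),\qquad
 \Delta\omega=0,\quad \delta\omega=0,\quad \tang\omega=\varphi\in\Omega^p(\partial M).
\]
For $p=0$ it is the operator of the anisotropic Calder\'on problem. Its quadratic form is
\begin{equation}\label{energy}
 Q_g(\varphi):=\inf\bigl\{\|d\omega\|_{L^2(M,g)}^2:\omega\in\Omega^p(M),\ \tang\omega=\varphi\bigr\}.
\end{equation}
This formula makes sense for every continuous metric. We ask whether $(M,g)$ is determined by the values of $Q_g$ on forms supported in a given boundary patch.

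Uniqueness was first proved under analyticity assumptions, by Lassas--Uhlmann \cite{LU} for functions and by Krupchyk--Lassas--Uhlmann \cite{KLU} for the complete Cauchy data of the Hodge Laplacian. Guillarmou--S\'a Barreto \cite{GS} treated Einstein metrics when $p=0$. For $\Lambda_g$, Jin--Wang \cite{JW} proved uniqueness for analytic metrics and for smooth metrics with harmonic curvature. The scalar problem for arbitrary smooth metrics was recently solved in \cite{OAI}. C\^arstea--Feizmohammadi--Krupchyk--Uhlmann \cite{CFKU} simplified that proof and also recovered the manifold and lower order terms.

These arguments begin by finding the boundary jet of the metric. Without regularity at the boundary, the conclusion itself can fail. Daud\'e--Kamran--Nicoleau \cite{DKN} constructed nonisometric metrics, smooth in the interior and H\"older continuous up to the measured set, with equal scalar partial data. Our purpose is to locate the transition between these two behaviors, and to prove uniqueness up to it in every degree.

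\subsection{Partial-data uniqueness under quadratic curvature growth}
Let $\rho:=\dist_g(\cdot,\partial M)$. We call a Riemannian metric $g$ \emph{admissible} if it is continuous on $M$, smooth on $M^\circ$, and
\begin{equation}\label{admissible}
 |\nabla^k\Rm_g|\leq C_k\,\rho^{-2-k},\qquad k\geq0.
\end{equation}
The constants $C_k$ are arbitrary, and no modulus of continuity is required. Smooth metrics are admissible. So are metrics of the form $g_0+t^\alpha b$ with $\alpha>0$, or $g_0+b/\log t$, near the boundary, where $g_0,b$ are smooth and $t$ is a boundary defining function.

\begin{theorem}\label{main}
Let $g_j$ be admissible metrics on compact connected oriented $n$-manifolds $M_j$, $j=1,2$, where $n\geq3$, and let $0\leq p\leq n-2$. Let $\kappa:\Gamma_1\to\Gamma_2$ be a smooth diffeomorphism between nonempty connected open sets $\Gamma_j\subset\partial M_j$. Assume
\begin{equation}\label{data}
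 Q_{g_1}(\kappa^*\varphi)=Q_{g_2}(\varphi),\qquad \varphi\in\Omega^p_c(\Gamma_2).
\end{equation}
Then there is a smooth diffeomorphism $F:M_1^\circ\to M_2^\circ$, with continuous boundary values $\kappa$ on $\Gamma_1$, such that:
\begin{enumerate}[label=(\roman*)]
\item If $n\neq2p+2$, then $F^*g_2=g_1$. In particular, $F$ extends to an isometry of the metric spaces $M_1$ and $M_2$.
\item If $n=2p+2$, then $F^*g_2=e^{2f}g_1$ for some $f\in C^\infty(M_1^\circ)$.
\end{enumerate}
\end{theorem}

In case (ii), \eqref{energy} is conformally invariant, so the factor cannot be removed. For smooth metrics, equality of the partial operators implies equality of the boundary metrics \cite[Theorem~1.1]{JW}, and hence \eqref{data}. Thus neither analyticity nor harmonic curvature is needed for the uniqueness statements of \cite{JW}. For $p=0$, Theorem~\ref{main} extends the uniqueness in \cite{OAI} to metrics having no derivative at the boundary.

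\subsection{Optimality of the growth rate}

\begin{theorem}\label{sharp}
Let $n\geq3$, and let $\varpi:(0,\infty)\to[1,\infty)$ satisfy $\varpi(\rho)\to\infty$ as $\rho\to0$. On a cylinder $M=[0,t_0]\times\mathbb T^{n-1}$ there are continuous metrics $g_1,g_2$ of different volumes, smooth away from $\Gamma=\{0\}\times\mathbb T^{n-1}$, such that
\[
 |\nabla^k\Rm_{g_j}|\leq C_k\bigl(\varpi(\rho)/\rho\bigr)^{2+k},\qquad k\geq0,
\]
and $Q_{g_1}=Q_{g_2}$ on $\Omega^0(\Gamma)$.
\end{theorem}

The proof combines the conformal change of \cite{DKN} with a version of Miller's counterexample to unique continuation \cite{Mil} adapted to $\varpi$. We do not prove optimality for $p\geq1$. Nor do we treat metrics that are merely Lipschitz in the interior.

\subsection{Continuous metrics with harmonic curvature}
For metrics with harmonic curvature, $\nabla^aR_{abcd}=0$, continuity already implies \eqref{admissible}.

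\begin{corollary}\label{harmonic}
Theorem~\ref{main} applies to metrics that are continuous on $M_j$, and smooth with harmonic curvature on $M_j^\circ$. This includes Einstein metrics.
\end{corollary}

We now describe the proof of Theorem~\ref{main}. Following \cite{JW}, we encode the data in the projection onto exact $(p+1)$-forms. From \cite{OAI} we take the idea of a mixed kernel $K(x,y)$, which solves the equation of $g_1$ in $x$ and that of $g_2$ in $y$, and of continuing it toward the diagonal through tubes of negatively curved conformal metrics. The energy estimate on these tubes uses the multiplier of \cite{CFKU}.

Both \cite{OAI} and \cite{CFKU} start from smooth metrics that coincide on one side of a hypersurface. Here the metrics are known to agree only to order zero, and their curvature is unbounded. We therefore regard the boundary as the infinity of a hyperbolic space, in which both operators have bounded geometry. Two new steps make this work. First, the higher moments of $K$ and the difference of the conformal classes satisfy a system of finite type. Its nonzero model solutions grow, in hyperbolic norm, toward the boundary. This gives a contraction estimate that requires no initial jets (Lemma~\ref{contraction}), and bounds the moments by an arbitrarily high power of the tube radius. Second, we subtract from $K$ a kernel having only a pole on the diagonal. The remaining errors are small enough to be summed over the exponentially growing hyperbolic volume. The radius can then be sent to zero by induction. Neither step uses harmonic coordinates, which the data on forms do not provide.

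\subsection*{Plan of the paper}
Section~\ref{sec:local} states the local uniqueness result and constructs the mixed kernel. Section~\ref{sec:tube} continues and estimates it outside tubes. Section~\ref{sec:moments} studies its moments and proves the local result. Theorem~\ref{main} and Corollary~\ref{harmonic} are proved in Section~\ref{sec:global}, and Theorem~\ref{sharp} in Section~\ref{sec:sharp}.

\section{The local problem and the mixed projection kernel}\label{sec:local}

\subsection{The local uniqueness statement}
Put $q:=p+1$, so that $1\leq q\leq n-1$. A \emph{field} for $g$ is a $q$-form $u\in L^2_{\rm loc}$ with $du=0$ and $\delta_gu=0$ weakly. This notion is invariant under bi-Lipschitz changes of coordinates. If $n=2q$, both it and the $L^2$ product are conformally invariant.

Write $x=(x',t)\in\R^n$, $H:=\{t>0\}$ and $E^-:=E\cap\{t<0\}$. We abbreviate $\|\cdot\|_{L^2(E)}$ to $\|\cdot\|_E$. On a ball $B_0$ centered at the origin, consider the following data.
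\begin{enumerate}[label=(A\arabic*)]
\item The metrics $g_1,g_2$ are measurable, agree on $B_0^-$, and tend to the Euclidean metric as $x\to0$. They are smooth on $B_0\cap H$, where $t^{|\alpha|}\partial^\alpha g_j\to0$ as $x\to0$ for each $\alpha\neq0$.
\item The operators $\sP_j$ are self-adjoint contractions on $L^2(B_0;\Lambda^q,g_j)$, with $d\sP_jf=0$ and $\delta_{g_j}(\sP_jf-f)=0$.
\item If $f\in L^2(B_0^-)$, then $\sP_1f=\sP_2f$ on $B_0^-$.
\end{enumerate}

\begin{proposition}\label{local}
Under (A1)--(A3), there is a bi-Lipschitz map $F$ between neighborhoods of $0$, equal to the identity for $t\leq0$ and smooth for $t>0$, with $dF\to I$ at $0$. It satisfies $F^*g_2=g_1$ if $n\neq2q$, and is conformal from $g_1$ to $g_2$ if $n=2q$.
\end{proposition}

We equip $H$ with the hyperbolic metric $t^{-2}dx^2$ and its distance $d_H$. The \emph{Whitney coordinates} at $y\in H$ are $(x-(y',0))/t_y$. When passing to them, we multiply kernels by $t_y^n$ and second order operators by $t_y^2$. An object is \emph{negligible} if, in Whitney coordinates at $y$, it tends to zero locally with all derivatives as $y\to0$. Thus the Hodge Laplacians $\Delta_j$ of $g_j$ differ negligibly from the flat one. By dilating about $0$, we can make finitely many derivatives of a negligible object as small as we wish on a given bounded part of $H$.

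Let $\sP_0$ be the flat projection onto closed forms. Its symbol is $|\xi|^{-2}\xi\wedge\iota_\xi$, and we denote its kernel by $\sK_0$. Under dilations of balls shrinking to $0$, the operators $\sP_j$ converge weakly to $\sP_0$. Indeed, a weak limit $u$ of $\sP_jf$ is a closed $L^2$ form with $u-f$ coclosed. We also note that
\begin{equation}\label{nonzero}
 \sK_0(\cdot,0)\vartheta\ \text{ vanishes on no nonempty open set},\qquad 0\neq\vartheta\in\Lambda^q.
\end{equation}
Otherwise it would be supported at $0$, by analyticity. Then $|\xi|^{-2}\xi\wedge\iota_\xi\vartheta$ would be a constant form divisible by every $\xi$, hence zero. This forces $\iota_\xi\vartheta=0$ for all $\xi$.

\subsection{Propagation of smallness across the boundary}
We use the standard Carleman estimate \cite[Theorem~3.11]{LLR} in the following form. Let $L$ be a smooth system whose principal part is the Laplacian of a metric. Suppose that, on a compact set, $d\varphi\neq0$ and $\tr_\pi\nabla^2\varphi>0$ for every two-plane $\pi$ containing $\nabla\varphi$. This condition is conformally invariant, and we call such a $\varphi$ a \emph{Carleman weight}. Then, for $w\in H^2$ supported in that set and large $\tau$,
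\begin{equation}\label{carleman}
 \tau^{3/2}\|e^{\tau\varphi}w\|+\tau^{1/2}\|e^{\tau\varphi}\nabla w\|\leq C\|e^{\tau\varphi}Lw\|.
\end{equation}
The constants are stable under small smooth perturbations of $L$ and $\varphi$.

For a small fixed $\gamma>0$, define on $H$
\[
 \phi:=t^{1/2}+\gamma\bigl((1+|x|^2)^{1/4}-1\bigr).
\]
The hyperbolic Hessian of $-\log t$ has eigenvalues $0,1,\ldots,1$. That of $-t^{1/2}$ has eigenvalues $t^{1/2}(-\frac14,\frac12,\ldots,\frac12)$. All hyperbolic derivatives of $(1+|x|^2)^{1/4}$ of positive order are $O(t^{1/2})$. Consequently, in the hyperbolic metric and for every two-plane $\pi$,
\begin{equation}\label{phi}
 \tr_\pi\nabla^2(-\phi)\geq\tfrac15t^{1/2},\qquad |\nabla^k\phi|\leq C_kt^{1/2}\quad(k\geq1),\qquad t\partial_t\phi\geq\tfrac12t^{1/2}.
\end{equation}
Differentiating along generators also shows that $\phi\leq\phi(y)$ on the downward cone
\[
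 \cC(y):=\{z\in H:|z'-y'|\leq t_y-t_z\}.
\]

\begin{lemma}\label{threeball}
For each $\theta\in(0,1)$ there are $c,C>0$ with the following property. If $B$ is a ball centered on $\partial H$ and contained in a small neighborhood of $0$, then every field $u$ for $g_j$ on $B$ satisfies
\[
 \|u\|_{cB}\leq C\|u\|_{B^-}^{\theta}\|u\|_B^{1-\theta}.
\]
\end{lemma}

\begin{proof}
It suffices to treat $\theta=1/4$, since $k$ iterations give $\theta=1-(3/4)^k$.

For every $\eps>0$, balls $D$ centered on $\partial H$ and sufficiently near $0$ satisfy
\begin{equation}\label{onestep}
 \|u\|_D\leq C_\eps\|u\|_{(2D)^-}+\eps\|u\|_{2D}.
\end{equation}
To see this, consider a rescaled, $L^2$-bounded sequence of fields $u_k$ whose metrics tend uniformly to the flat one. With the flat codifferential, $du_k=0$ and $\delta u_k=\delta e_k$, where $e_k\to0$ in $L^2$. Ellipticity of $d+\delta$ gives a subsequence converging in $L^2_{\rm loc}$ to a flat field. Analyticity of flat fields then gives \eqref{onestep} by contradiction.

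Rescale $B$ to a fixed ball $B(0,\ell_0)$, large compared with $\{\phi\leq3\}$. Let $N$ be a large constant, and normalize $\|u\|_B=1$ and $\|u\|_{B^-}=\sigma_0^{2N}$. Let $I(\sigma)$ be the norm of $u$ on $\{|x'|<\ell_0/2+2\sigma,\ 0<t<\sigma\}$. Summing the squares of \eqref{onestep} over balls of radius $2\sigma$ gives $I(\sigma)\leq C\sigma_0^{2N}+4^{-2N-1}I(4\sigma)$. Hence
\begin{equation}\label{slab}
 I(\sigma)\leq C\sigma^{2N},\qquad \sigma_0\leq\sigma\leq1.
\end{equation}

Put $\varphi=-N\log t-\tau\phi$ with $\tau\geq0$. By \eqref{phi}, in Whitney coordinates at $y$, the functions $(\varphi-\varphi(y))/(N+\tau t_y^{1/2})$ range in a compact family of Carleman weights. Apply \eqref{carleman} with a partition of unity by unit hyperbolic balls. For large $N$ the commutators are absorbed, and
\[
 \|e^\varphi w\|\leq C\|e^\varphi t^2\Delta_jw\|,\qquad w\in C_c^\infty(\{\phi<4\}).
\]
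Take for $w$ the field $u$, cut off in the layers $\sigma_0<t<2\sigma_0$ and $2<\phi<3$. By interior estimates and \eqref{slab}, these layers contribute $O(\sigma_0^N)$ and $O(e^{-2\tau})$. Thus $\|u\|_{\{\phi<1\}}\leq C(e^\tau\sigma_0^N+e^{-\tau})$. Now choose $e^{-\tau}=\sigma_0^{N/2}$. If $\|u\|_{B^-}=0$, run the argument with any $\sigma_0>0$ and let $\sigma_0\to0$.
\end{proof}

In particular, unique continuation holds for fields from $\{t<0\}$ into $H$.

\subsection{The mixed kernel and the transfer operator}
The next lemma is a theorem on extension from a cross, as in \cite[Section~3]{OAI}.

\begin{lemma}\label{mixed}
There are $R_0>0$ and a smooth double form $K(x,y)$, defined for $x,y\in H$ near $0$ with $d_H(x,y)>R_0$, such that:
\begin{enumerate}[label=(\roman*)]
\item $K$ is a field for $g_1$ in $x$ and for $g_2$ in $y$, and $K-\sK_0$ is negligible.
\item $K(\cdot,y)$ and $*_{g_1}K(\cdot,y)$ are exact on hyperbolic spheres about $y$.
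\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a small ball centered on $\partial H$ near $0$. Put $A=100B\setminus\overline B$ and $A'=50B\setminus2\overline B$. Lemma~\ref{threeball} and the interior three-ball inequality give $\theta>0$, and then $c>0$, such that
\[
 \|v\|_{A'}\leq C\|v\|_{A^-}^\theta\|v\|_A^{1-\theta},\qquad
 \|u\|_{cB}\leq C\|u\|_{B^-}^{1-\theta/2}\|u\|_B^{\theta/2}
\]
for fields $v$ for $g_2$ and $u$ for $g_1$. The constants do not depend on $B$.

Let $\mathcal H\subset L^2(B)$ be the space of fields for $g_1$, let $\Pi$ be the projection onto it, and let $J:\mathcal H\to L^2(B^-)$ be restriction. The map $J$ is injective. Hence $\mathcal H$ is the orthogonal sum of the spectral subspaces $\mathcal H_k$ on which $e^{-k-1}<|J|\leq e^{-k}$, $k\geq0$. For $f\in L^2(cB)$, write $\Pi f=\sum e_k$ accordingly. The second inequality above gives $\|e_k\|\leq Ce^{-k(1-\theta/2)}\|f\|$. Choose $f_k\in L^2(B^-)$ with $J^*f_k=e_k$ and $\|f_k\|\leq e^{k+1}\|e_k\|$.

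By self-adjointness, $(\sP_1f)|_A$ depends only on $\Pi f$. Thus $\sP_2f_k=\sP_1f_k=\sP_1e_k$ on $A^-$. The first inequality now gives $\|\sP_2f_k\|_{A'}\leq Ce^{-k\theta/2}\|f\|$. Therefore $f\mapsto\sum\sP_2f_k$ is bounded from $L^2(cB)$ to $L^2(A')$. Its kernel on $cB\times A'$ is a field in each variable. It equals the kernel of $\sP_1$ for $t_y<0$. By (A3) and unique continuation in $y$, it equals the kernel of $\sP_2$ for $t_x<0$.

For different balls, these kernels agree by unique continuation in $x$. They define $K$ on $\{|t_x|<c'|x-y|\}$ for a small $c'>0$. Exchanging the indices defines $K$ on $\{|t_y|<c'|x-y|\}$. A point of both sets lies in a product of two balls centered on $\partial H$ on which both kernels are defined. They agree when $t_x,t_y<0$, and so throughout that product. The two sets cover $\{d_H>R_0\}$ for large $R_0$. The bounds are scale invariant, and every rescaled limit equals $\sK_0$ by unique continuation. This proves (i).

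Fix $y$. Using the kernel of $\sP_2$ for $t_x<0$, we see that $K(\cdot,y)$ is a field on a Euclidean ball about $0$ with the hyperbolic ball of radius $R_0$ removed. On an annulus $A'$ surrounding $y$, it is a limit of forms $\sP_1f$ with $f$ supported in $B$. Both $\sP_1f$ and $*_{g_1}(\sP_1f-f)$ are closed on $100B$. Hence all periods of $K(\cdot,y)$ and of its dual vanish, which is (ii).
\end{proof}

A kernel with $\Delta_1K=0$ in $x$ and $\Delta_2K=0$ in $y$ will be called a \emph{joint solution}. Suppose that it is defined for $x$ in an annulus around $y$. Let $\chi$ vanish near the inner ball and equal one near the outer sphere. For $u$ with $\Delta_1u=0$ on the outer ball, set
\begin{equation}\label{transfer}
 Tu(y):=\int\bigl\langle\Delta_1(\chi K(\cdot,y)),u\bigr\rangle\,dV_{g_1}.
\end{equation}
By Green's formula, $Tu$ does not depend on $\chi$. Hence $\Delta_2Tu=0$. For the kernel of Lemma~\ref{mixed}, $Tu$ is a field for $g_2$. For $\sK_0$ we have $T=d\delta$.

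\section{Continuation and estimates outside a tube}\label{sec:tube}

\subsection{Shrinking a tube}
Let $s(x,y)$ be the distance of an auxiliary metric $\widehat g$, below its injectivity radius. We denote by $\perp$ the components orthogonal to the geodesic joining $x$ and $y$, and consider the condition
\begin{equation}\label{convex}
 \nabla^2s\bigl((v,w),(v,w)\bigr)\geq\mu\bigl(|v^\perp|^2+|w^\perp|^2\bigr),\qquad 0<\mu\leq1.
\end{equation}
The next lemma is a case of the continuation criterion in \cite[Proposition~3.3]{OAI} and \cite[Proposition~2.2]{CFKU}. We give a direct proof, since we need it for systems and with uniform bounds. Here $\Delta_2$ may be any system with the principal part of a Laplacian.

\begin{lemma}\label{shrink}
Suppose that \eqref{convex} holds when $y=y_0$ and $s=R$, and that the injectivity radius near $y_0$ exceeds $3R$. Suppose that the principal metrics of $\Delta_j$ are conformal to metrics $\widehat g_j$ with $|\widehat g_j-\widehat g|+|\nabla^{\widehat g}\widehat g_j|\leq c_n\mu$, where $c_n>0$ is small.

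For every neighborhood $Y$ of $y_0$ there is $\eps>0$ such that each joint solution on $\{R+\eps<s<3R,\ y\in Y\}$ extends to $\{R-\eps<s<3R\}$ for $y$ within distance $\eps$ of $y_0$. Local bounds for the extension follow from bounds on a compact part of the original domain. The constants and $\eps$ are stable under small smooth perturbations of $\Delta_1,\Delta_2$.
\end{lemma}

\begin{proof}
Put $V(y)=\{s(\cdot,y)\leq R\}$ and fix $x_0\in\partial V(y_0)$. Let $v,w$ be normal coordinates at $x_0,y_0$, with first axes along the geodesic from $y_0$ to $x_0$. With $\nu=\mu/100$, set
\[
 \varphi=v_1+\nu|v|^2,\qquad \Psi=w_1+3\nu w_1^2-\tfrac\mu4|w^\perp|^2.
\]
Near these points, $\varphi$ and $-\Psi$ are Carleman weights for $\Delta_1$ and $\Delta_2$. We have $s-R=v_1-w_1+\frac12\nabla^2s+O(|v|^3+|w|^3)$. Thus, for $s\leq R$ and small $v,w$,
\begin{equation}\label{split}
 \varphi(x)\leq\varphi(x)-(s-R)-3\nu(s-R)^2\leq\Psi(y)-c(|v|^2+|w|^2).
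\end{equation}

Choose a small ball $X$ about $x_0$. By \eqref{split}, there are $b>0$ and an open ball $V$ slightly larger than $V(y_0)$ such that $\varphi<-b$ on $V\cap(X\setminus\frac12X)$. Define $\widetilde\varphi$ on $V$ to be $\max(\varphi,-b)$ in $X$ and $-b$ elsewhere. Shrink $Y$ to a ball on which $V(y)\Subset V$ and $\Psi>-b/2$. For some $a>0$ and small $\eps$, \eqref{split} gives
\[
 \widetilde\varphi(x)\leq\Psi(y)-3a,\qquad s(x,y)\leq R+2\eps,\quad y\in Y\setminus\tfrac12Y.
\]
Let $\Delta_1u=0$ on $V$, with $\|e^{-\tau\widetilde\varphi}u\|_V=1$. Then $|Tu|+|\nabla Tu|\leq Ce^{\tau(\Psi-3a)}$ on $Y\setminus\frac12Y$. Apply \eqref{carleman} with weight $-\Psi$ to a cutoff of $Tu$. Interior estimates give $|Tu(y)|\leq Ce^{-2a\tau}$ on a fixed neighborhood of $y_0$.

Fix such a $y$ and one component of $Tu(y)$. By Hahn--Banach, this functional is represented by $m_\tau\in L^2(V)$ with $\|e^{\tau\widetilde\varphi}m_\tau\|\leq Ce^{-2a\tau}$. Ellipticity and unique continuation give $\|z\|_{H^2}\leq C\|\Delta_1z\|$ on $H_0^2(V)$. The form $m_\tau-\Delta_1(\chi K)$ is orthogonal to all $L^2$ solutions on $V$, so it equals $\Delta_1z_\tau$ for some $z_\tau\in H^2_0(V)$. The form $K_\tau=\chi K+z_\tau$ then satisfies $\Delta_1K_\tau=m_\tau$, equals $K$ outside $V$, and obeys
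\[
 \|K_{\tau+1}-K_\tau\|_{H^2}\leq Ce^{(b-2a)\tau}.
\]
Apply \eqref{carleman} with weight $\varphi$ to this difference, cut off in $X\setminus\frac12X$. We obtain
\[
 \|e^{\tau\varphi}(K_{\tau+1}-K_\tau)\|_{\frac12X}\leq Ce^{-2a\tau}.
\]
Hence $K_\tau$ converges, along the integers, to a solution on $\{\varphi>-a\}\cap\frac12X$. Near $x_0$, the limit agrees with $K$ by unique continuation along outward radial segments. It is bounded uniformly in $y$, and therefore continuous in $y$ by compactness and unique continuation. The equation in $y$ persists, by testing in $y$ and using unique continuation in $x$. A finite cover of $\partial V(y_0)$ completes the proof.
\end{proof}

\begin{proposition}\label{initial}
For every $\eta>0$, the mixed kernel extends to $\{d_H>\eta\}$ for $y$ sufficiently close to $0$, and $K-\sK_0$ is negligible there.
\end{proposition}

\begin{proof}
Let $R\leq R_0$ be the infimum of the radii for which the assertion holds, and suppose that $R>0$. The hyperbolic distance satisfies \eqref{convex} with $\mu=\tanh(R/2)$. In Whitney coordinates, Lemma~\ref{shrink} applies with the same constants at all $y$ near $0$. It gives a locally uniformly bounded extension to $\{d_H>R-\eps\}$. All its limits equal $\sK_0$ by analyticity, which contradicts the definition of $R$.
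\end{proof}

\subsection{An energy estimate for thin tubes}
By a \emph{profile} we mean a smooth function $r=e^{-\Theta}$ with $\Theta\geq1$ and, in the hyperbolic metric,
\begin{equation}\label{profile}
 |\nabla^k\Theta|\leq C_k\Theta^{C_k},\qquad \tr_\pi\nabla^2\Theta\geq c_0|\nabla\Theta|-\tfrac12\quad\text{for all two-planes }\pi.
\end{equation}
The constants $c_0>0$ and $C_k$ are fixed. We assume that $\sup r$ is sufficiently small, and that the operators are sufficiently close to flat in Whitney coordinates.

Put $\widehat g=(tr)^{-2}g_1$. In terms of the nearly hyperbolic metric $t^{-2}g_1$, its sectional curvature is
\[
 r^2\bigl(\sec(\pi)-\tr_\pi\nabla^2\Theta-|\nabla\Theta|_{\pi^\perp}^2\bigr)\leq-r^2/4.
\]
Let $\ell=r(y)^{-99/100}$. By the first bound in \eqref{profile}, the $\widehat g$-ball of radius $\ell$ about $y$, rescaled to unit size, is close to Euclidean in $C^{10}$. In the same sense, $\log r$ and $\log t$ are close to constants on it. For $1\leq s\leq r^{-9/10}$, with $r=r(y)$, we deduce
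\begin{equation}\label{distance}
 \eqref{convex}\text{ holds with }\mu=cr^2s,\qquad |\nabla^2s|\leq C_n/s,\qquad |\Delta_xs-\Delta_ys|\leq Cs^2\ell^{-3}.
\end{equation}
The first assertion follows from the second variation formula, because Jacobi fields are nearly affine. For the last, $\Delta_x(s^2)$ is smooth and constant to first order on the diagonal. Its antisymmetric part therefore vanishes there to third order.

The main multiplier in the following proof is that of \cite{CFKU}.

\begin{lemma}\label{energylemma}
Write the principal symbol of $\Delta_2$ as $g_1^{-1}+h$, and assume $|h|+|t\partial h|\leq r^{10}$. There is $N_0=N_0(n)$ such that every smooth $W$ on $\{s\geq1\}$, with compact support in $\{s<r^{-9/10}\}$, satisfies
\[
 \int_{s\geq2}t_y^{-4}|W|^2\,dx\,dy\leq C\int_{s\geq1}r^{-N_0}\bigl(|\Delta_1W|^2+|\Delta_2W|^2\bigr)\,dx\,dy.
\]
\end{lemma}

\begin{proof}
All norms, divergences and integrals in the proof refer to $\widehat g\oplus\widehat g$ on $\{s\geq1\}$. We work componentwise in the coordinate frame, and $\eps$ denotes constants that can be made as small as needed. Put
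\[
 U=(tr)(x)^{\frac{n-2}2}(tr)(y)^{\frac{n-2}2}W,\qquad \widehat g_2^{-1}=(tr)^2(g_1^{-1}+h).
\]
By the conformal covariance of the scalar Laplacian, both $\dv_x(\widehat g^{-1}dU)$ and $\dv_y(\widehat g_2^{-1}dU)$ are bounded by $Cf+\eps r|\nabla U|+C\ell^{-2}|U|$, where $f=(tr)^n(|\Delta_1W|+|\Delta_2W|)$. Since $\ell^{-2}\leq\eps r/s$, they are bounded by
\[
 e:=Cf+\eps r\bigl(|\nabla U|+|U|/s\bigr).
\]
For a symmetric tensor $A$ and a vector field $Y$ vanishing at $s=1$, integration by parts gives
\begin{equation}\label{multiplier}
 -2\int\dv(A\,dU)\,YU=\int 2A^{ij}\nabla_iY^kU_jU_k-(\nabla_YA)(dU,dU)-(\dv Y)A(dU,dU).
\end{equation}
Let $b=(s-1)^a$, where $a=a(n)$ is large.

First take $A=\widehat g^{-1}\oplus(-|d_ys|_{\widehat g_2}^{-2}\widehat g_2^{-1})$, $\sX=A\,ds$ and $Y=b\sX$. Then $\sX s=0$, and $A$ is within $Cr^{10}$ of $\widehat g^{-1}\oplus(-\widehat g^{-1})$ in $C^1$. The integrand on the right of \eqref{multiplier} is
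\[
 2b'|\sX U|^2+2b\nabla^2s(A\,dU,A\,dU)+b\,O\bigl(|\Delta_xs-\Delta_ys|+r^{10}\bigr)|\nabla U|^2.
\]
We have $s^2\ell^{-3}\leq\eps r^2s$ and $b'\geq b/s$. Thus \eqref{distance} and the Cauchy--Schwarz inequality give
\begin{equation}\label{first}
 \int b'|\sX U|^2+r^2bs|\nabla^\perp U|^2\leq C\int bs\,e^2+\eps\int r^2bs|\nabla U|^2.
\end{equation}

Next take $A=\widehat g^{-1}\oplus\widehat g_2^{-1}$ and $Y=r(y)^2b_1\nabla s$, where $b_1'=bs$ and $b_1(1)=0$. Note that $b_1\leq bs^2/a$. Since $|\nabla s|^2=2$, the integrand is
\[
 r^2bs\bigl(2|\nabla U|^2-2|\sX U|^2-4|\nabla^\perp U|^2+O(a^{-1}+\eps)|\nabla U|^2\bigr).
\]
Using $rs\leq1$ and \eqref{first}, we obtain $\int r^2bs|\nabla U|^2\leq C\int bs\,e^2$.

Finally, $\dv(r(y)^2b\nabla_xs)\geq r^2b/s$ implies $\int r^2bs^{-1}|U|^2\leq4\int r^2bs|\nabla U|^2$. The $\eps$-terms in $e$ can now be absorbed, so that
\[
 \int r^2bs^{-1}|U|^2\leq C\int bs\,f^2.
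\]
In Euclidean terms this implies the assertion, with $N_0=a+1$.
\end{proof}

\section{Moment contraction and local rigidity}\label{sec:moments}

\subsection{Moments and the choice of coordinates}
Fix a large integer $m$, depending only on $n$; it will be specified in Section~\ref{sec:induction}. A multi-index $\alpha$ is \emph{reduced} if $\alpha_n\leq1$. The reduced monomials form a basis of the graded ring
\[
 \cR=\bigoplus_k\cR_k:=\C[\zeta]/(\zeta\cdot\zeta).
\]
This ring is an integrally closed domain, because the null cone is an irreducible hypersurface whose singular set has codimension $n-1\geq2$. We represent $\partial^\alpha$ by $\zeta^\alpha$. The flat operator $d\delta$ then has symbol $S(\zeta)=-\zeta\wedge\iota_\zeta$. This matrix is nonzero at every nonzero null vector.

Let $D_y=B(y,t_y/2)$. For reduced $\alpha$ with $|\alpha|\leq m+2$, choose matrix solutions of $\Delta_1u_{y,\alpha}=0$ on $D_y$ such that
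\[
 \partial^\beta u_{y,\alpha}(y)=\delta_{\alpha\beta}I,\qquad \beta\text{ reduced},\quad|\beta|\leq m+2.
\]
To obtain them, solve the Dirichlet problem with the corresponding flat harmonic polynomials as boundary data, and then correct by a matrix close to the identity. These solutions depend smoothly on $y$ and differ negligibly from the flat ones.

We use Proposition~\ref{initial} with the fixed radius $1/100$ to define $Tu_{y,\alpha}$ near $y$. In the flat case,
\[
 \sum_{|\alpha|=3}Tu_{y,\alpha}(z)\zeta^\alpha=((z-y)\cdot\zeta)S(\zeta).
\]
Choose a real complement $\mathcal Z$ of $\cR_1S$ in $\cR_3\otimes\operatorname{End}\Lambda^q$. By the implicit function theorem, there is a unique $z=F(y)$ near $y$ for which the left side belongs to $\mathcal Z$. The map $F$ is smooth, and $F-\mathrm{id}$ is negligible. Extended by the identity to $t\leq0$, it is bi-Lipschitz near $0$. This will be the map of Proposition~\ref{local}.

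Replace $K(x,y)$ by $K(x,F(y))$, changing only the independent variable and keeping the frames. Transport $\Delta_2$ accordingly. Multiply it by a scalar function so that its principal symbol is $g_1^{-1}+h$ with $h^{nn}=0$. Then $h$ takes values in $\cR_2$ and is negligible. It vanishes exactly where $F$ is conformal. Proposition~\ref{initial} remains valid. Define
\[
 a_k(y,\zeta):=\sum_{|\alpha|=k}Tu_{y,\alpha}(y)\zeta^\alpha,\qquad
 A_k:=\sum_{i\leq k}a_i(y,\partial),\qquad
 \cN:=\sum_{k=3}^mt^{2-k}|a_k|.
\]
Then $a_3\in\mathcal Z$, and $A_m$ differs negligibly from $S(\partial)$. In particular, $\cN$ is bounded.

\subsection{Contraction along downward cones}
Let $r$ be a profile with $r\leq r(y)$ on each cone $\cC(y)$. For a given $\Phi\geq2$, consider the hypothesis
\begin{equation}\label{hyp}
 K\text{ extends to }\{r(y)\leq d_H\leq1\},\text{ and there }t_y^n|K|\leq r(y)^{-n-1},\qquad \phi(y)<2\Phi.
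\end{equation}
In the next two lemmas, the problem has been dilated so that the negligible quantities are small on $\{\phi<2\Phi\}$. The constants are independent of $r$ and $\Phi$.

\begin{lemma}\label{contraction}
If \eqref{hyp} holds, then on $\{\phi<\Phi\}$,
\[
 \cN+|h|+|t\partial h|\leq Cr^{(m-n-3)/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. An approximate intertwining relation.}
Use Whitney coordinates at $y$. Placing the cutoff in \eqref{transfer} at scale $r$ gives $|Tu(y)|\leq Cr^{-n-1}\sup_{B(y,3r)}|u|$. For a solution $u$, the difference $u-\sum_{|\alpha|\leq m}u_{y,\alpha}\partial^\alpha u(y)$ has zero $m$-jet at $y$. Hence
\begin{equation}\label{taylor}
 |Tu(y)-A_mu(y)|\leq Cr^{m-n-1}\|u\|_{C^{m+1}(B(y,3r))}.
\end{equation}
Divide by $\Delta_1$ to write $-\Delta_2A_m=B\Delta_1+E$, where $E$ contains only reduced derivatives, of order at most $m+2$. For $u=u_{y,\beta}$, we have $Eu=\Delta_2(Tu-A_mu)$. The function $Tu-A_mu$ is $O(r^{m-n-1})$ on $B(y,r)$ and has bounded derivatives. Interpolation on that ball shows that all coefficients of $E$ at $y$ are $O(r^{m-n-3})$. These coefficients also have bounded derivatives.

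Let $\cC_J=\cC(y)\cap\{t>2^{-J}\}$, with $J$ to be chosen. Since $r\leq r(y)$ there, a second interpolation gives
\begin{equation}\label{Ebound}
 \|E\|_{C^{n+m}(\cC_J)}\leq C_Jr(y)^{(m-n-3)/2}.
\end{equation}

\smallskip\noindent\emph{Step 2. The model system.}
Put $\mathbf a=(a_3,\ldots,a_m)$ and $a_{m+1}=0$. Define
\[
 \mathcal L_k(\mathbf a,h):=2\zeta\cdot\partial a_k+\sum_i\partial_i^2a_{k+1}+\delta_{k3}hS,\qquad 3\leq k\leq m,
\]
with products taken in $\cR$ and with $a_3\in\mathcal Z$. We regard $\mathcal L$ as a map
\[
 \mathcal X:=\prod_kH^{n+k}(\cC_J)\times H^{n+2}(\cC_J)\longrightarrow\mathcal Y:=\prod_kH^{n+k-1}(\cC_J).
\]

We use the following theorem of Smith \cite{Smi}. If a homogeneous first order operator $\mathcal D$ with constant coefficients has injective symbol at all $\xi\in\C^n\setminus0$, then on a bounded Lipschitz domain $\|a\|_{H^{i+1}}\leq C(\|\mathcal Da\|_{H^i}+\|a\|_{L^2})$. Its kernel is a finite-dimensional space of polynomials.

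This applies to $a_k\mapsto\zeta\cdot\partial a_k$, since $\cR$ is a domain. It also applies to the same map on $\mathcal Z$, taken modulo $\cR_2S$. Indeed, suppose that $(\xi\cdot\zeta)a_3=hS$. As $S$ does not vanish on the punctured cone, the quotient $h/(\xi\cdot\zeta)$ is regular there. By normality it belongs to $\cR_1$. Thus $a_3\in\cR_1S$, and so $a_3=0$.

The map $h\mapsto hS$ is injective. Descending induction on $k$ now shows that $\mathcal L$ has closed range and a finite-dimensional kernel of polynomials. A kernel element with $\mathbf a=0$ on the base $\Sigma$ of $\cC_J$ is zero. Otherwise, take the largest $k$ with $a_k\neq0$, and the lowest power of $t-2^{-J}$ in $a_k$. Its coefficient contradicts injectivity of the symbol at $\xi=dt$. Consequently
\begin{equation}\label{korn}
 \|(\mathbf a,h)\|_{\mathcal X}\leq C_0\Bigl(\|\mathcal L(\mathbf a,h)\|_{\mathcal Y}+\sup_\Sigma|\mathbf a|\Bigr).
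\end{equation}
The cones $\cC_J$ are similar, with ratios between $1/2$ and $2$. Hence $C_0$ is independent of $J$.

\smallskip\noindent\emph{Step 3. The contraction.}
For $3\leq k\leq m$, compare $\mathcal L_k(\mathbf a,h)$ with the part of $E$ of order $k+1$. The coefficients $a_i$ with $i<k$ enter that part only through the product $ha_{k-1}$. The difference is therefore a linear combination, with negligible coefficients, of
\[
 h\ \ (k=3),\qquad a_{k-1}\ \ (k\geq4),\qquad \partial^{\leq1}a_k,\qquad \partial^{\leq2}a_i\ \ (i>k).
\]
Once $J$ is fixed, dilation makes its norm in $\mathcal Y$ at most $(2C_0)^{-1}\|(\mathbf a,h)\|_{\mathcal X}$. On $\Sigma$ we have $|\mathbf a|\leq2^{-J}\cN$, because $k\geq3$. By \eqref{Ebound}, \eqref{korn} and Sobolev embedding,
\[
 \bigl(\cN+|h|+|t\partial h|\bigr)(y)\leq C_12^{-J}\sup_{\cC(y)}\cN+C_Jr(y)^{(m-n-3)/2},
\]
with $C_1$ independent of $J$. Choose $J$ with $C_12^{-J}\leq1/2$. The same inequality holds at each $z\in\cC(y)$, and $\cC(z)\subset\cC(y)$. Since $\cN$ is bounded, its supremum can be absorbed.
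\end{proof}

\subsection{Subtraction of the pole}
Let $K^0(\cdot,y)$ be the solution on $D_y$ of
\[
 \langle\Delta_1K^0(\cdot,y),u\rangle=A_2u(y)\quad(u\in C_c^\infty(D_y)),\qquad K^0=K\text{ on }\partial D_y.
\]
It is defined for all $x\neq y$ in $D_y$. Put $L:=m/4-2n-1$.

\begin{lemma}\label{pole}
Assume \eqref{hyp}, and let $\phi(y)<\Phi/2$. In Whitney coordinates at $y$, for $0<d_H\leq1/5$,
\[
 |K^0|\leq C|x-y|^{-n},\qquad |\Delta_2K^0|\leq Cr^{L-2}|x-y|^{-n-2}.
\]
Moreover, $|K-K^0|\leq Cr^L$ for $r^{1/4}/2\leq d_H\leq1/4$.
\end{lemma}

\begin{proof}
Let $G_y$ be the Dirichlet Green kernel of $\Delta_1$ on $D_y$. Its derivatives of order $k$ are $O(|x-y|^{2-n-k})$, which gives the first bound. Outside the region where $\chi\neq1$, Green's formula for $\chi K-K^0$ gives
\[
 (K-K^0)(x,y)=(T-A_2)[G_y(\cdot,x)](y).
\]
If $d_H\geq r^{1/4}/2$, the $C^{m+1}$ norm of $G_y(\cdot,x)$ on $B(y,3r)$ is $O(r^{-(m+n)/4})$. The last assertion follows from \eqref{taylor} and Lemma~\ref{contraction}.

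On $1/10\leq d_H\leq1/4$, the kernel $K-K^0$ has bounded derivatives. Interpolation in $y$ at scale $r$ shows that $Z:=\Delta_2K^0=\Delta_2(K^0-K)$ is $O(r^{L-2})$ on a slightly smaller annulus. For fixed $y$, the distribution $\Delta_1Z$ is supported at $y$ and has order at most four. After changing $Z$ by a distribution supported at $y$, it contains only reduced derivatives. Green's formula with the solutions $u_{y,\alpha}$ bounds their coefficients by $Cr^{L-2}$. Subtracting the corresponding derivatives of $G_y$ leaves a regular solution of size $O(r^{L-2})$. This proves the remaining bound.
\end{proof}

\subsection{Proof of Proposition~\ref{local}}\label{sec:induction}

\begin{proof}[Proof of Proposition~\ref{local}]
\emph{Step 1. A family of profiles.}
For $\lambda\geq1$ and $\sigma\in\R$, let $\psi=\psi_\lambda(\sigma)$ be the positive root of $\psi/\lambda-1/\psi=\sigma$. It is increasing and convex in $\sigma$, with $\psi'=\psi^2/(1+\psi^2/\lambda)$. Hence $|\psi^{(k)}|\leq C_k\psi^{k+1}$. We also have
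\[
 \psi_\lambda\leq\psi_{2\lambda}\leq2\psi_\lambda,\qquad \psi_\lambda\leq1/|\sigma|\quad(\sigma<0),\qquad \psi_\lambda\geq\sqrt\lambda\quad(\sigma\geq0).
\]
For small $\eta>0$, set
\[
 \Theta_\lambda:=\log(1/\eta)+\psi_\lambda(1-\phi),\qquad r_\lambda:=e^{-\Theta_\lambda}.
\]
We have $t^{1/2}\psi_\lambda(1-\phi)\leq2(1+\psi_\lambda)$. By \eqref{phi}, the $r_\lambda$ are therefore profiles, with constants independent of $\lambda$ and $\eta$. They satisfy \eqref{profile} even without the term $-1/2$, and they do not increase along downward cones.

We claim that \eqref{hyp} holds for $r_\lambda$ whenever $\lambda$ is a power of two. The parameters are chosen in the order $m$, $\eta$, $\Phi$, and finally the dilation. If $\lambda=1$, or if $\phi(y)\geq2$, then $e^{-2}\eta\leq r_\lambda(y)\leq\eta$. In these cases the claim follows from Proposition~\ref{initial}, since $|\sK_0|\leq C|x-y|^{-n}$. It remains to pass from $\lambda$ to $2\lambda$ near a point $y_*$ with $\phi(y_*)\leq2$.

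\smallskip\noindent\emph{Step 2. Continuation.}
The function $d_*=\log\cosh d_H(\cdot,y_*)$ has bounded hyperbolic derivatives. Let $\mathsf M(a,b)$ be a regularized maximum. It is smooth, convex and nondecreasing, satisfies $\mathsf M_a+\mathsf M_b=1$ and $0\leq\mathsf M-\max\leq1$, and equals the maximum if $|a-b|\geq1$. For a small $\beta=\beta(n)>0$, the functions
\[
 \Theta^v:=\mathsf M\bigl(\Theta_\lambda/8,\ \Theta_{2\lambda}-\beta d_*+v\bigr),\qquad v\leq2,
\]
satisfy \eqref{profile} uniformly, by convexity of $\mathsf M$. Their profiles $r$ obey $e^{-3}r_\lambda^2\leq r\leq r_\lambda^{1/8}$. They equal $r_\lambda^{1/8}$ outside
\[
 \mathcal K:=\{\beta d_*\leq2\Theta_\lambda+3\}.
\]
This set is compact in $H$, because $\Theta_\lambda$ is bounded. On $\{\phi\geq2\}$ the bound for $\Theta_\lambda$ is independent of $\lambda$. We can therefore choose $\Phi$, independently of $\lambda$ and $y_*$, so that $\mathcal K\subset\{\phi<\Phi/4\}$.

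For large $m$ and small $\eta$, Lemma~\ref{contraction} gives $|h|+|t\partial h|\leq r^{10}$. Let $s_v$ be the distance associated with $\Theta^v$. By \eqref{distance}, Lemma~\ref{shrink} applies to $s_v$ with $R=1$. For very negative $v$, the induction hypothesis already defines $K$ on $\{s_v\geq1\}$. Let $v_0\leq2$ be the supremum of the values for which $K$ extends to this set. Applying Lemma~\ref{shrink} to $s_{v_0}$ at finitely many points near $\mathcal K$ extends $K$ to $\{s_{v_0}>1-\eps\}$. Thus $v_0=2$, and $K$ is defined on $\{s\geq1\}$, where from now on $s=s_2$.

\smallskip\noindent\emph{Step 3. The bound.}
Let $\chi_0$ equal one on $[0,1]$ and vanish on $[2,\infty)$. On $\{s\geq1\}$ put
\[
 W=\chi_0\bigl(d_H(x,y)/r_\lambda(y)^{1/4}\bigr)(K-K^0).
\]
On its support, $y\in\mathcal K$ and $s\leq Cr^{-7/8}<r^{-9/10}$. Also $d_H\geq cr_\lambda^2$ there. Lemma~\ref{pole}, with interior estimates for $\Delta_1+\Delta_2$ in the cutoff region, gives
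\[
 |\Delta_1W|+|\Delta_2W|\leq Ct_y^{-n-2}r_\lambda^{L-2n-6}.
\]
Use Whitney coordinates at $y_*$. On $\mathcal K$ we have $t^{-1}\leq2e^{d_*}$ and $r_\lambda^2\leq Ce^{-\beta d_*}$. Choose $m$ so large that $\beta(L-2n-6-N_0)\geq n+4$. Lemma~\ref{energylemma} then gives
\[
 \int_{s\geq2}t_y^{-4}|W|^2\,dx\,dy\leq C\int_{\mathcal K}t^{-4}r_\lambda^{2(L-2n-6-N_0)}\,dV_H\leq C\int_He^{-nd_*}\,dV_H\leq C.
\]

At $y_*$ we have $r\leq e^{-2}r_{2\lambda}$. Suppose that $r_{2\lambda}(y_*)\leq d_H(x,y_*)\leq1/6$. The ball of radius $cr_{2\lambda}(y_*)$ about $(x,y_*)$ in $\R^{2n}$ then lies in $\{s\geq2\}$. By the last estimate and Lemma~\ref{pole}, the $L^2$ norm of $K$ on this ball is bounded. Hence $|K(x,y_*)|\leq Cr_{2\lambda}(y_*)^{-n}$. For $1/6\leq d_H\leq1$, the kernel is bounded by Proposition~\ref{initial}. The constant is independent of $\eta$ and $\lambda$, so \eqref{hyp} follows for $r_{2\lambda}$ if $\eta$ is small. This closes the induction.

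Let $\lambda\to\infty$. On $\{\phi<1\}$, Lemmas~\ref{contraction} and \ref{pole} give $h=0$ and $K=K^0$. Thus $F$ is conformal, which finishes the proof if $n=2q$.

\smallskip\noindent\emph{Step 4. The conformal factor.}
Suppose that $n\neq2q$, and write $F^*g_2=e^{2f}g_1$. By unique continuation, $K(\cdot,y)$ is a field on a punctured ball about $y$. It is $O(|x-y|^{-n})$. By Lemma~\ref{mixed}(ii), on the sphere of radius $\eps$ about $y$ we can write $K=d\alpha_1$ and $*K=d\alpha_2$, with $\alpha_i=O(\eps^{1-n})$. If $\Delta_1u=0$, then $\delta du=-d\delta u$, and the formulas of Green and Stokes give
\[
 Tu(y)=\int\bigl(\pm K\wedge*du\pm\delta u\wedge*K\bigr)=\int\bigl(\pm\alpha_1\wedge*d\delta u\pm d\delta u\wedge\alpha_2\bigr).
\]
Letting $\eps\to0$ shows that $Tu(y)$ depends only on $w(y)$, where $w=d\delta u$. After pulling back the frames by $F$, we obtain a smooth matrix $\mathsf a$, close to the identity, such that
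\begin{equation}\label{algebraic}
 d(\mathsf aw)=0,\qquad \delta_{g_1}\bigl(e^{(n-2q)f}\mathsf aw\bigr)=0
\end{equation}
for all such $w$. Their values at $y$ span $\Lambda^q$.

For a complex null covector $\zeta\neq0$, let $E_\zeta$ be the range of $\zeta\wedge\iota_\zeta$. It is also the common kernel of $\zeta\wedge$ and $\iota_\zeta$. Take $u$ with leading term $(\zeta\cdot(x-y))^3\vartheta$. Then \eqref{algebraic} gives $\mathsf aE_\zeta\subset E_\zeta$. Suppose that $q<n/2$, and let $\zeta_1,\ldots,\zeta_q$ span a totally null $q$-plane. The image of $\zeta_1\wedge\cdots\wedge\zeta_q$ under $\mathsf a$ is divisible by each $\zeta_i$, so this form is an eigenvector. Such forms make up a connected set that spans $\Lambda^q\otimes\C$. Hence $\mathsf a$ is scalar. For $q>n/2$, conjugate by the Hodge star.

Now \eqref{algebraic} and $1\leq q\leq n-1$ imply $d\mathsf a=0$ and $df=0$. Since $dF\to I$ at the origin, (A1) gives $f=0$.
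\end{proof}

\section{Global partial-data uniqueness}\label{sec:global}

In this section, we identify $\Gamma_1$ and $\Gamma_2$ by $\kappa$ and denote both by $\Gamma$.

\subsection{The boundary metric and adapted charts}

\begin{lemma}\label{boundary}
The metrics $h_j$ induced on $\Gamma$ are equal if $n\neq2q$, and conformal if $n=2q$.
\end{lemma}

\begin{proof}
For a constant metric $dt^2+h$ on $H$, the form with tangential Fourier transform
\[
 \widehat\omega=e^{-t|\xi|}\bigl(\widehat\varphi+\sqrt{-1}\,|\xi|^{-1}dt\wedge\iota_\xi\widehat\varphi\bigr)
\]
lies in $L^2$ and has trace $\varphi$. Its differential is a field, with squared norm a universal multiple of $\int|\xi|_h^{-1}|\xi\wedge\widehat\varphi|_h^2\sqrt{\det h}\,d\xi$.

This is the limit of the rescaled energies $Q_g$ of inputs concentrating at a point of $\Gamma$. Cutoffs of $\omega$ give the upper bound. For the lower bound, let $u$ be a weak limit of the differentials of almost minimizers. The zero extension of $u-d\omega$ is closed, while $d\omega$ has a coclosed extension by reflection. They are orthogonal, so $\|u\|\geq\|d\omega\|$.

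By \eqref{data}, the expression $|\xi|_h^{-1}|\xi\wedge\vartheta|_h^2\sqrt{\det h}$ is the same for $h_1$ and $h_2$. Thus $|\xi|_{h_1}/|\xi|_{h_2}$ is rational. Positive quadratic forms in $n-1\geq2$ variables are irreducible over $\R$, so $h_2=c^2h_1$. Substitution gives $c^{n-2q}=1$.
\end{proof}

\begin{lemma}\label{charts}
Let $g$ be admissible, and let $X$ be a smooth boundary chart in which $g(0)$ is Euclidean. There is a bi-Lipschitz chart $\widetilde X$, smooth in the interior and equal to $X$ on the boundary, in which $g$ has the limits required in (A1).
\end{lemma}

\begin{proof}
By \eqref{admissible} and the volume lower bound, the injectivity radius is at least $c\rho$ \cite{CGT}. Thus balls of radius $c\rho$, rescaled to unit size, are precompact in $C^\infty$. A partition of unity gives a smooth function $\widetilde\rho\asymp\rho$, less than half the injectivity radius, with $|\nabla^k\widetilde\rho|\leq C_k\rho^{1-k}$. For a radial mollifier $\chi$, put
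\[
 \widetilde X(x)=\int_{T_xM}X(\exp_x\widetilde\rho(x)v)\,\chi(v)\,dv.
\]
Let $x_k$ tend to the center of the chart, and rescale by $\rho(x_k)^{-1}$. By continuity of $g$, the rescaled maps $X$ subconverge uniformly to a distance-preserving map. The smooth limit of the metrics is therefore flat. The rescaled maps $\widetilde X$ converge smoothly to the same affine isometry. This proves the limits in (A1), and also $|\widetilde X-X|=o(\rho)$. The smooth convergence gives the bi-Lipschitz bounds for points at distance at most $c\rho$. The estimate on $\widetilde X-X$ gives them for all other pairs.
\end{proof}

\subsection{The collar map}
For $\varphi\in\Omega_c^p(\Gamma)$, let $E_j\varphi$ be the element of least norm in the closure of $\{d\omega:\tang\omega=\varphi\}$ in $L^2(M_j)$. It is a field. Polarization gives
\begin{equation}\label{pairing}
 \langle E_j\varphi,d\omega\rangle=Q_{g_j}(\varphi,\tang\omega).
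\end{equation}
We shall also use a density fact. If the zero extension of $\omega$ across the boundary lies in $L^2$ together with its differential, then $d\omega$ is in the closure of $d\Omega^p_c(M_j^\circ)$. This follows by translating inward in charts and mollifying.

Fix $x_0\in\Gamma$. If $n=2q$, multiply $g_2$ by a constant so that $h_1(x_0)=h_2(x_0)$. By Lemma~\ref{boundary}, there are boundary charts at $x_0$, equal on $\Gamma$, in which both $g_j(0)$ are Euclidean. Attach a small Euclidean lower half-ball $U$ along its flat face $\Gamma_0\Subset\Gamma$. Put $\widetilde M_j=M_j^\circ\cup\Gamma_0\cup U$. As in \cite{JW}, let $\sP_j$ be the orthogonal projection onto the closure of $d\Omega_c^p(\widetilde M_j)$.

Within that closure, the orthogonal complement of $d\Omega_c^p(M_j^\circ)$ is the closure of the pairs $(E_j\tang\omega,d\omega)$, where $\omega\in\Omega^p_c(U\cup\Gamma_0)$. By \eqref{data}, the norm of such a pair does not depend on $j$. Hence, for each $f\in L^2(U)$, there is a single sequence $\omega_k$ such that
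\begin{equation}\label{approx}
 \sP_jf=\lim_k\,(E_j\tang\omega_k,\,d\omega_k),\qquad j=1,2.
\end{equation}
In the charts of Lemma~\ref{charts}, the compressions of $\sP_j$ to a small ball satisfy (A1)--(A3). Proposition~\ref{local} provides a map $F$ near $x_0$. We claim that
\begin{equation}\label{matching}
 F^*E_2\varphi=E_1\varphi,\qquad \varphi\in\Omega_c^p(\Gamma).
\end{equation}
Extend the difference by zero to $U$. It is closed, since both $E_j\varphi$ have the same closed extension to $U$. It is coclosed by \eqref{pairing}, \eqref{data} and the density fact, because $F$ is the identity on $U$. Lemma~\ref{threeball} now proves \eqref{matching}.

The point $x_0$ was arbitrary. From now on, we keep one choice of $U$ and $\sP_j$. The next lemma follows the separation argument of \cite[Section~4]{JW}.

\begin{lemma}\label{separation}
For distinct $x,z\in M_j^\circ$, the map $\varphi\mapsto(E_j\varphi(x),E_j\varphi(z))$ is surjective.
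\end{lemma}

\begin{proof}
Let $(\vartheta,\vartheta')$ annihilate its range, and let $\sK_j$ be the kernel of $\sP_j$. By \eqref{approx}, the field $\sK_j(\cdot,x)\vartheta+\sK_j(\cdot,z)\vartheta'$ vanishes on $U$. By unique continuation it vanishes on $M_j^\circ\setminus\{x,z\}$. Rescaling at $x$ and using \eqref{nonzero} gives $\vartheta=0$. Likewise $\vartheta'=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider all smooth local maps from $M_1^\circ$ to $M_2^\circ$ that satisfy \eqref{matching} and are isometric, or conformal if $n=2q$. By Lemma~\ref{separation}, they agree on overlaps and define an injective map $F$. Let $\cO$ be the component of its domain that contains a one-sided neighborhood of $\Gamma$. Then
\begin{equation}\label{projections}
 \sP_1F^*f=F^*\sP_2f\quad\text{on }\cO,\qquad f\in L^2(F(\cO)).
\end{equation}
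Indeed, extend $F$ by the identity on $U$. The difference of the two sides is a field. It vanishes on $U$ by self-adjointness, \eqref{approx} and \eqref{matching}, and so on $\cO$ by unique continuation.

Suppose that $\cO\neq M_1^\circ$. Choose a small geodesic ball $D\subset\cO$, with closure in $M_1^\circ$, whose boundary contains a point $x_1\notin\cO$.

\smallskip\noindent\emph{Step 1. There is no interior limit point.}
Suppose that $F(x)\to x_2\in M_2^\circ$ along a sequence in $D$ tending to $x_1$. Choose $\binom nq$ inputs $\varphi_i$ such that the forms $E_j\varphi_i(x_j)$ are a basis for both $j$. By Lemma~\ref{separation}, a generic choice will do. Then \eqref{matching} expresses $\Lambda^q(dF)$ as a smooth invertible matrix function of $(x,F(x))$ near $(x_1,x_2)$. The map $\Lambda^q$ is a finite covering from $GL_n(\R)$ onto a closed subgroup. Hence $dF$ is bounded as long as $F$ stays near $x_2$. By convexity, $F$ is Lipschitz on $D$ near $x_1$. Repeated differentiation makes it smooth up to $\partial D$, with invertible differential.

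Extend $F$ to a local diffeomorphism, use it to identify the charts, and straighten $\partial D$. If $n=2q$, also change $g_2$ conformally so that the metrics agree on $D$. By \eqref{projections}, conditions (A1)--(A3) hold, with $D$ as the lower side. Proposition~\ref{local} extends $F$ isometrically, or conformally, across $x_1$. The extension satisfies \eqref{matching} by Lemma~\ref{threeball}, and is smooth by the formula for $\Lambda^q(dF)$. Thus $x_1\in\cO$, a contradiction.

It follows that $\varrho:=\dist(F(\cdot),\partial M_2)$ tends to zero as $x\to x_1$ in $D$. By injectivity, no limit point of $F$ belongs to $\Gamma$.

\smallskip\noindent\emph{Step 2. A lower bound on the differential.}
Write $F^*g_2=\sigma^2g_1$ and $\mu=\sigma/\varrho$. Let $x(\tau)$ be the point at distance $\tau$ from $x_1$ on the radius of $D$. We claim that $\limsup_{\tau\to0}\tau\mu(x(\tau))>0$.

Suppose not. Then $\tau(\log\varrho)'\to0$, and so $\varrho\geq c\tau^{1/10}$. The Schouten tensors satisfy
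\[
 F^*\mathrm{Sch}_{g_2}=\mathrm{Sch}_{g_1}+w^{-1}\nabla^2w-\tfrac12w^{-2}|dw|^2g_1,\qquad w=1/\sigma.
\]
By \eqref{admissible}, the function $u=\sigma^{-1/2}$ obeys $u''\geq-C(1+\mu^2)u$ along the radius. Thus $z=\tau u'/u$ satisfies $\tau z'\geq z-z^2-o(1)$. For all small $\tau$, it follows that either $z\geq3/4$ throughout or $z\leq1/4$ throughout. In the first case $\sigma\geq c\tau^{-3/2}$, contradicting $\tau\mu\to0$. In the second, $\sigma\leq C\tau^{-1/2}$. Then $\varrho\leq\int_0^\tau\sigma\leq C\tau^{1/2}$, again a contradiction.

\smallskip\noindent\emph{Step 3. There is no boundary limit point.}
Choose $\tau_k\to0$ with $\tau_k\mu(x(\tau_k))\geq c$. On $B_k=B(x(\tau_k),\tau_k/2)$, let $z_k$ maximize $\mu\dist(\cdot,\partial B_k)$. Then $\mu(z_k)\to\infty$, and $\mu\leq2\mu(z_k)$ on the ball of radius $c/(4\mu(z_k))$ about $z_k$.

Rescale $M_1$ by $\mu(z_k)$ and $M_2$ by $1/\varrho(z_k)$. Along a subsequence, they converge to $\R^n$ and to the Euclidean half-space. In the interior the convergence is smooth, by Lemma~\ref{charts}. The rescaled conformal factors are bounded on a fixed ball and equal one at its center. The scalar curvature equation for $\sigma^{(n-2)/2}$, Harnack's inequality and elliptic regularity give a smooth conformal limit $F_\infty$. By Liouville's theorem it is a M\"obius map, and it is an isometry if $n\neq2q$. In both cases $F_\infty^*$ is unitary and preserves closed $L^2$ forms, so it commutes with $\sP_0$.

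Let $f$ be smooth and supported in a small ball in the image of $F_\infty$. By \eqref{projections}, the rescaled operators satisfy
\[
 \|\sP_2f\|^2=\langle\sP_2f,f\rangle\longrightarrow\langle\sP_0f,f\rangle.
\]
The zero extension of $\sP_2f$ across $\partial M_2\setminus\overline{\Gamma_0}$ is closed. Its weak limit $u$ is therefore closed on $\R^n$ and vanishes on a half-space. Moreover, $\|u\|^2\leq\|\sP_0f\|^2=\langle u,\sP_0f\rangle$. Hence $u=\sP_0f$. As $f$ is arbitrary, this contradicts \eqref{nonzero}.

We have shown that $\cO=M_1^\circ$. Exchanging the manifolds proves that $F$ is onto. Its boundary values on $\Gamma$ are those of the collar maps. In the isometric case, $F$ extends to the metric completions, which are $M_1$ and $M_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{harmonic}]
Harmonic curvature implies an equation $\nabla^*\nabla\Rm=\Rm*\Rm$; see \cite[Section~5]{JW}. By interior estimates, a curvature bound on a ball yields scale-invariant bounds for all derivatives. It is thus enough to bound $\rho^2|\Rm|$.

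Suppose that this function is unbounded. Maximize $(\rho-\eps)^2|\Rm|$ on $\{\rho\geq\eps\}$, rescale so that $|\Rm|=1$ at the maximum point, and let $\eps\to0$. The rescaled metrics are noncollapsed and satisfy $|\Rm|\leq4$ on balls whose radii tend to infinity. They subconverge smoothly to a nonflat manifold. By continuity of $g$ on $M$, however, the limit is isometric to $\R^n$. This is a contradiction.
\end{proof}

\section{Nonuniqueness under faster curvature growth}\label{sec:sharp}

We construct a solution that passes through modes of increasing frequency and vanishes to infinite order at the boundary, as in \cite{Mil,Man}. The symmetric correction matrix is of the kind used in \cite{KLP}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Choose a smooth function $\varpi_0(t)\to\infty$ such that, for small $t$,
\[
 \varpi_0(t)\leq\min\Bigl\{\log(1/t),\inf_{\rho\leq2t}\varpi(\rho)\Bigr\},\qquad |(t\partial_t)^k\varpi_0|\leq C_k\quad(k\geq1).
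\]
Let $\theta'=-\varpi_0/t$, define $t_j$ by $\theta(t_j)=j$, and put $k_j=\lfloor t_j^{-2}\rfloor$. Let $[j]\in\{1,2\}$ have the parity of $j$. Choose $\chi$ supported in $(-3/4,3/4)$ and equal to one on $[-2/3,2/3]$. Choose $\widetilde\chi$ supported in $(-1,1)$ and equal to one on the support of $\chi$. Define
\begin{gather*}
 f_j=\exp\bigl(-t^{-1}-t^{-1/2}(\theta-j)^2\bigr),\qquad u=\sum_j\chi(\theta-j)f_j\cos(k_jx_{[j]}),\\
 b_i=1+\sum_{[j]=i}\widetilde\chi(\theta-j)\Bigl(\frac{f_j''}{k_j^2f_j}-1\Bigr),\qquad i=1,2.
\end{gather*}
On $|\theta-j|\leq1$, we have $t/t_j\to1$ and $f_j'/f_j=t^{-2}+O(t^{-3/2}\varpi_0)$. Hence $b_i\to1$ as $t\to0$, and $|\partial_t^kb_i|\leq C_k(\varpi_0/t)^k$. The function $u$ vanishes to infinite order at $t=0$.

With $\gamma_0=\operatorname{diag}(1,b_1,b_2,1,\ldots,1)$ in the coordinates $(t,x_1,x_2,\ldots)$, we have
\[
 \dv(\gamma_0\nabla u)=\sum_je_j(t)\cos(k_jx_{[j]}),
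\]
where $e_j$ is supported in $2/3\leq|\theta-j|\leq3/4$. On each of these disjoint intervals, one index $i=j\pm1$ satisfies $|\theta-i|\leq1/3$. There $f_j/f_i\leq\exp(-t^{-1/2}/3)$, and
\[
 u=f_i(\cos X+\sigma\cos Y),\qquad X=k_ix_{[i]},\quad Y=k_jx_{[j]},\quad \sigma=\chi(\theta-j)f_j/f_i.
\]
In the variables $(X,Y)$, the symmetric matrix
\[
 B=\begin{pmatrix}2\sigma\sin^2Y-\cos X\cos Y&-2\sin X\sin Y\\-2\sin X\sin Y&0\end{pmatrix}
\]
satisfies $B\nabla u=f_i(\sin X\cos X\cos Y,\ 2\sin^2X\sin Y)$. Thus $\dv(B\nabla u)=f_i\cos Y$. On each interval, subtract from $\gamma_0$ the tensor $(e_j/f_i)B$, written in the original coordinates. The sum of these corrections vanishes to infinite order at $t=0$. For small $t_0$, we obtain a continuous positive symmetric matrix $\gamma_1$ on $M$ with
\[
 \dv(\gamma_1\nabla u)=0,\qquad \gamma_1|_{t=0}=I,\qquad |\partial^\alpha\gamma_1|\leq C_\alpha(\varpi_0/t)^{|\alpha|}.
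\]

Set $g_1=(\det\gamma_1)^{1/(n-2)}\gamma_1^{-1}$. Following \cite{DKN}, put $c=1+\eps u$ and $g_2=c^{4/(n-2)}g_1$. Both metrics satisfy the stated curvature bounds. If $v$ is smooth and vanishes at $t=t_0$, then
\[
 \|d(cv)\|_{g_1}^2-\|dv\|_{g_2}^2=\int_M\gamma_1\nabla c\cdot\nabla(cv^2)=0,
\]
because $c$ is a solution and $\nabla c=0$ on $\Gamma$. Since $c=1$ on $\Gamma$, this proves $Q_{g_1}=Q_{g_2}$ on $\Omega^0(\Gamma)$. Finally, the volume $\int(1+\eps u)^{2n/(n-2)}dV_{g_1}$ of $g_2$ is strictly convex in $\eps$. For some small $\eps$ it differs from the volume of $g_1$.
\end{proof}

\end{document}
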